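\documentclass[11pt]{amsart}
\usepackage{lmodern,microtype,amssymb,amsmath,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=1.08in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Claim}[theorem]{Claim}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\bB}{\mathbf B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\jz}{\langle z\rangle}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
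\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[A stable Type II singularity]{Mean curvature flows asymptotic to a pair of oriented planes, and a stable Type II singularity in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find a nonempty open set of embedded $2$-spheres in $\R^4$ whose mean curvature flows have a Type II first singularity. At each singular point the tangent flow is a pair of planes meeting along a line, and every smooth non-flat blow-up limit is a Joyce--Lee--Tsui translator. Thus generic singularities in codimension two need not be modelled on self-shrinkers. The proof uses a classification of the ancient symplectic flows in $\R^4$ with entropy less than three, with no Lagrangian or exactness hypothesis: they are unions of planes, complex conics and Joyce--Lee--Tsui translators.
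\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Sph^2$ be the unit sphere of orthogonal complex structures inducing the standard orientation of $\R^4$. An oriented plane $P\subset\R^4$ is a complex line for exactly one $g_P\in\Sph^2$. A pair of distinct oriented planes $P,Q$ has a well known desingularization in two cases. If $g_P=g_Q$, then equality holds in the angle criterion of Nance \cite{Nance} and Lawlor \cite{Lawlor}, and $P\cup Q$ is the asymptotic cone of the Lawlor necks. If $P$ and $Q$ meet along a line, at the angle
\[
 \sigma=\dist(g_P,g_Q)\in(0,\pi),
\]
then the criterion fails. In this case $P\cup Q$ is the blow-down at time $-\infty$ of a translating solution $L_\sigma$ of mean curvature flow, found by Joyce, Lee and Tsui \cite{JLT}; see Section \ref{ss:JLT}. We call the images of $L_\sigma$ under similarities \emph{Joyce--Lee--Tsui translators}.

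Both models are Lagrangian, and the first uniqueness theorems for them assumed this. For Lawlor necks in higher dimensions, Imagi, Joyce and Oliveira dos Santos \cite{IJS} treated exact special Lagrangians. Li and Wang \cite{LW}, building on Lee \cite{Lee}, recently removed both the Lagrangian and the exactness hypotheses. On the parabolic side, after work of Lambert, Lotay and Schulze \cite{LLS}, it was shown by Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} that an exact almost calibrated ancient Lagrangian flow with the blow-down of $L_\sigma$ moves by translation. Almost calibrated Lagrangian translators with such a blow-down are classified in the recent preprint \cite{Tr}.

The reason to classify these models is to learn which of them occur in singularities, and which cannot be perturbed away. For closed embedded surfaces in $\R^3$, generic flows have only spherical and cylindrical singularities \cite{CM12,CCMS,CCS,BK}. In $\R^4$, the question whether $L_\sigma$ can be a blow-up limit was raised for Lagrangian flows in \cite{JLT,NT}, and Joyce \cite{Joyce} described a mechanism that should produce it. Han and Li \cite{HL} conjectured that symplectic translators are never blow-up limits. Singularities which persist under Lagrangian perturbations were found by Neves \cite{Neves13} and, with a neck pinch as the model, by Sz\'ekelyhidi \cite{Sz}.

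We show that the translator occurs, and that it survives \emph{all} small perturbations of the initial surface.

\begin{theorem}\label{thm:main}
For every $\sigma\in(0,\pi)$ and $\eps>0$ there is a nonempty open subset $\cU$ of the space of smooth embeddings of the $2$-sphere in $\R^4$ with the following property. Let $\Sigma_t$ be the mean curvature flow of an element of $\cU$, and let $X$ be any singular point at the first singular time. Then:
\begin{enumerate}[label={\normalfont(\roman*)}]
\item the tangent flow at $X$ is a static pair of multiplicity one planes meeting along a line, at an angle $\sigma'$ with $|\sigma'-\sigma|<\eps$;
\item smooth non-flat blow-up limits at $X$ exist, and each of them is similar to $L_{\sigma'}$.
\end{enumerate}
In particular the singularity is of Type II.
\end{theorem}

No symmetry or Lagrangian condition is imposed on the elements of $\cU$. Embeddedness is not preserved by the flow in codimension two, and the construction makes use of this. The closest analogue is the cusp of an immersed plane curve, which is modelled on the grim reaper \cite{Angenent}.

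Call a flow \emph{symplectic} if $\langle g,J_0\rangle\geq c$ for some fixed $J_0\in\Sph^2$ and $c>0$, where $g:=g_{T\Sigma_t}$. Unlike the Lagrangian condition, this is an open condition on the tangent planes. Theorem \ref{thm:main} rests on the following parabolic counterpart, for surfaces, of the theorem of Li and Wang.

\begin{theorem}\label{thm:ancient}
A smooth, properly immersed, ancient symplectic mean curvature flow in $\R^4$ with entropy less than $3$ is a static union of at most two planes, a static conic which is complex for some element of $\Sph^2$, or a Joyce--Lee--Tsui translator.
\end{theorem}

\subsection{Sketch of the proof}
The main step is Proposition \ref{prop:drift}. If a symplectic flow is close at one scale to a pair $P\cup Q$ with $g_P\ne g_Q$, then it is close to the \emph{same} pair at all smaller scales, for as long as the Gaussian density stays close to $2$. Compactness only gives closeness to some pair. A priori this pair could drift until $g_P=g_Q$, where a neck pinch may take place.

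To prevent this we single out one sheet with a cutoff $\chi(g)$. Since the Gaussian area is invariant under rotations, the sheet can turn only because of a torque transmitted across the set where $\nabla\chi\ne0$. This torque is bounded by the Gaussian energy $\cE$ of $g$. If the planes are transverse, the torque is negligible. If they meet along a line, it is applied near that line, and does not change the dihedral angle to first order. So a drift of size $\eta$ changes $\dist(g_P,g_Q)$ by $O(\eta^2)$. On the other hand $g$ solves the harmonic map flow, and the total energy $\int\cE$ is bounded by the decrease of this distance. This gives $\eta\leq C\eta^2$.

In Section \ref{sec:ancient} we prove Theorem \ref{thm:ancient}. The maximum principle confines $g$ to the arc from $g_P$ to $g_Q$, so the flow is Lagrangian. It is not known to be exact, but Proposition \ref{prop:drift} yields a separation of the two sheets which replaces exactness in the linking argument of \cite{LSS}. Hence the flow translates. We identify it by two applications of the trace inequality of \cite{LW}. This last step overlaps with \cite{Tr}, and is included to keep the paper self-contained.

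In Section \ref{sec:main} we start from $L_\sigma$. Ahead of its tip it consists of two almost flat sheets, one above the other, and the speed of the tip is inversely proportional to the gap between them. We deform the upper sheet far ahead, so that after a short time the gap changes sign there. By the results above, as long as any nearby flow is smooth, its tip is modelled on a translator moving forward. Such a tip can neither stop nor enter the region where the gap is negative. So a singularity forms, and the same results identify it.

\section{Preliminaries}\label{sec:prelim}

\subsection{Flows and their limits}
A \emph{flow} is a smooth family of properly immersed oriented surfaces $\Sigma_t$ in $\R^4$ which moves by mean curvature and has bounded area ratios. As in \cite{LSS}, parametrizations need only exist locally in spacetime. We write $D$ and $\nabla$ for ambient and tangential derivatives, and $\bB_R$ for balls. For $X=(z_0,t_0)$ let
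\[
 \rho_X:=\frac{e^{-|z-z_0|^2/4(t_0-t)}}{4\pi(t_0-t)},\qquad \Theta(X,r):=\int_{\Sigma_{t_0-r^2}}\rho_X .
\]
The entropy is the supremum of $\Theta$. By Huisken's formula \cite{Huisken}, for compactly supported $u\geq0$,
\begin{equation}\label{eq:mono}
 \frac{d}{dt}\int_{\Sigma_t}u\rho_X\leq\int_{\Sigma_t}(\partial_t-\Delta)u\ \rho_X .
\end{equation}
The integral on the left is also nonincreasing for nonnegative subsolutions of polynomial growth \cite[Appendix]{LSS}.

The \emph{rescaled flow} $M_\tau:=e^{\tau/2}\Sigma_{-e^{-\tau}}$ has normal velocity $S:=H+z^\perp/2$. With $\rho:=(4\pi)^{-1}e^{-|z|^2/4}$, and for compactly supported vector fields $Y$ along $M_\tau$,
\begin{equation}\label{eq:firstvar}
 \partial_\tau(\rho\, d\cH^2)=-|S|^2\rho\, d\cH^2,\qquad
 \int_{M_\tau}\big(\Div Y-\tfrac12\langle z,Y\rangle\big)\rho=-\int_{M_\tau}\langle S,Y\rangle\rho .
\end{equation}

Flows with uniform area ratios subconverge to Brakke flows. By White's theorem \cite{White}, the convergence is smooth near each point where the limit has Gaussian density one, including points at the final time. In particular, if the limit is a static pair of distinct planes $P\cup Q$, the convergence is smooth away from $P\cap Q$ and from the initial time. It then holds in the varifold sense at every later time, because a thin neighborhood of $P\cap Q$ carries little area. We also use pseudolocality \cite[Theorem 1.5]{INS} and the Michael--Simon inequality $\|u\|_{L^2}\leq C\int(|\nabla u|+|H||u|)$ \cite{MS}.

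\subsection{Symplectic flows}
The Gauss map of a flow solves the harmonic map heat flow \cite{Wang03}. For its component $g$ we have, see also \cite{CL,Wang01},
\begin{equation}\label{eq:g}
 (\partial_t-\Delta)g=|\nabla g|^2g,\qquad |H|\leq C|\nabla g| .
\end{equation}
Suppose that $\langle g,J_0\rangle\geq c>0$ on the support of a function $\zeta:\R^4\to[0,1]$. Then $\Psi:=\langle g,J_0\rangle^{-1}$ satisfies $(\partial_t-\Delta)\Psi\leq-|\nabla g|^2$ there, so
\begin{equation}\label{eq:energy}
 (\partial_t-\Delta)(\zeta^2\Psi)\leq-\tfrac12\zeta^2|\nabla g|^2+C\big(|D\zeta|^2+|D^2\zeta|\big).
\end{equation}

A sequence of flows is \emph{admissible} if it has uniform area ratios and $\langle g,J_0\rangle\geq c$ on balls $\bB_{R_k}$, with $R_k\to\infty$ and with $J_0,c$ fixed. Limit planes are oriented by $\langle g,J_0\rangle>0$. With this convention $g$ is a continuous function of the unoriented tangent plane. The next lemma is a version of the structure theorems in \cite{CL,Wang01,Neves07}.

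\begin{lemma}\label{lem:planes}
Let the rescaled flows of an admissible sequence be defined on intervals $I_k\ni0$, with $|I_k|\to\infty$ and $\int_{I_k}\int|S|^2\rho\to0$. Then a subsequence of $M^k_0$ converges as measures to a finite sum of planes through the origin.
\end{lemma}
\begin{proof}
Let $\mu$ be a limit of $M_0^k$. By \eqref{eq:firstvar}, $\frac{d}{d\tau}\int\varphi\rho=\int(\langle D\varphi,S\rangle-\varphi|S|^2)\rho$, so $M^k_\tau\to\mu$ uniformly for bounded $\tau$. By \eqref{eq:mono} and \eqref{eq:energy}, the limiting energy $\iint\zeta^2|\nabla g|^2\rho$ on a bounded interval has a bound independent of the interval. Hence there are $\tau_k$ such that $M^k_{\tau_k}\to\mu$, while $\nabla g$ and $S$ tend to zero in $L^2$ on bounded sets. The same then holds for $H$ and $z^\perp$. The limit varifold $V$ is a stationary integral cone, and so a finite union of planar sectors \cite{AA}. For each smooth $\chi\geq0$ on $\Sph^2$ the varifold $\chi(g)V$ is also stationary, because $\nabla\chi(g)\to0$ in $L^1$. So the sectors with a given value of $g$ form a stationary varifold. They lie in complex lines for one complex structure, and these meet only at the origin. The constancy theorem shows that they fill out whole planes.
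\end{proof}

By a diagonal argument, tangent flows and blow-downs of limits of admissible sequences are static sums of planes. Thus the densities of such a limit are integers, and so is its entropy if it is ancient.

\begin{lemma}\label{lem:hull}
Let an admissible sequence converge at time $t_0$, as varifolds, to the sum of two planes $P,Q$. Then the distance from $g$ to the short arc $[g_P,g_Q]$ tends to zero, uniformly on compact subsets of $\{t>t_0\}$.
\end{lemma}
\begin{proof}
Let $v$ satisfy $\langle g_P,v\rangle\leq0$ and $\langle g_Q,v\rangle\leq0$. Put $a:=\langle g,v\rangle$ and $b:=\langle g,J_0\rangle$, and fix $p\geq\max(3,2/c)$. The function $u:=a_+^p(b-c/2)^{1-p}$ is convex in $(a,b)$, and $a\partial_au+b\partial_bu=u\,(b-pc/2)/(b-c/2)\leq0$. By \eqref{eq:g} it is a bounded subsolution in $\bB_{R_k}$. Apply \eqref{eq:mono} with a cutoff, whose contribution tends to zero. This gives $u\to0$ uniformly on compact subsets of $\{t>t_0\}$. The hemispheres $\{\langle\cdot,v\rangle\leq0\}$ intersect in the arc.
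\end{proof}

\subsection{The translator as a gradient graph}\label{ss:JLT}
Identify $\R^4=\C^2$, write $z_j=x_j+iy_j$, and let $e:=\partial_{x_2}$ and $\Omega:=dz_1\wedge dz_2$. The oriented Lagrangian planes are those for which $g$ lies on the equator orthogonal to the standard complex structure. Their Lagrangian angle $\theta=\arg\Omega$ is the longitude of $g$. On a Lagrangian surface $H=i\nabla\theta$, so the equation $H=e^\perp$ holds when $\theta+y_2$ is constant.

For $\alpha>0$ and $s\in\R$ put
\[
 b(s):=\int_{-\infty}^s\frac{|t|\,dt}{\sqrt{e^{t^2}(1+t^2/\alpha)-1}},\qquad
 \psi(s):=\int_{-\infty}^s\frac{b'(t)\,dt}{\alpha+t^2},\qquad w(s):=\sqrt{\alpha+s^2}\,e^{i\psi(s)} .
\]
The number $\sigma:=b(+\infty)$ increases continuously from $0$ to $\pi$ as $\alpha$ runs over $(0,\infty)$. The translator of \cite{JLT} is
\begin{equation}\label{eq:JLT}
 L_\sigma:=\big\{\big(u\,w(s),\ \tfrac12(s^2-u^2)+ib(s)\big):(u,s)\in\R^2\big\}.
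\end{equation}
Differentiating $1+s^2/b'^2=e^{s^2}(1+s^2/\alpha)$ gives $\psi+b+\arg(s+ib')=\pi$. Hence $\phi:=\psi(+\infty)=\pi-\sigma$. The surface is Lagrangian, and on it
\begin{equation}\label{eq:Omega}
 \Omega=w\,(s+ib')\big(1+u^2/|w|^2\big)\,du\wedge ds .
\end{equation}
We orient it so that $\theta=-b=-y_2$. Then $L_\sigma+te$ is a symplectic flow with entropy $2$ and blow-down
\begin{equation}\label{eq:PQ}
 P=\R\times\R\quad(\theta=0),\qquad Q=e^{i\phi}\R\times\R\quad(\theta=-\sigma).
\end{equation}

By \eqref{eq:JLT}, $L_\sigma$ is the graph $x=DU(y)$ over the strip $0<y_2<\sigma$, where
\begin{equation}\label{eq:U}
 U(y):=\tfrac12y_1^2\cot\psi(s)+\kappa(s),\qquad y_2=b(s),\qquad \kappa(s):=\tfrac12\int_{-\infty}^st^2b'(t)\,dt .
\end{equation}
With $\arccot$ taking values in $(0,\pi)$, the eigenvalues of $D^2U$ satisfy
\begin{equation}\label{eq:phase}
 \arccot\lambda_1+\arccot\lambda_2=\pi-y_2 .
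\end{equation}
Indeed this holds modulo $\pi$ because $\theta=-y_2$. It holds exactly at $y_1=0$, where the eigenvalues are $\cot\psi$ and $s/b'$.

\section{A pair of planes does not drift}\label{sec:drift}

In this section $P,Q$ are any oriented planes through the origin with $g_P\ne g_Q$, and $\langle g_P,J_0\rangle$ and $\langle g_Q,J_0\rangle$ are positive. They are transverse or they meet along a line.

\begin{proposition}\label{prop:drift}
Let $\Sigma^k_t$, $-1\leq t\leq t_k<0$, be an admissible sequence with $\Sigma^k_{-1}\to P\cup Q$ as measures. If $\liminf_k\Theta^k(0,\sqrt{-t_k})\geq2$, then $\Sigma^k_{t_k}/\sqrt{-t_k}\to P\cup Q$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:drift}}
The hypotheses and \eqref{eq:firstvar} give $\iint|S|^2\rho\to0$. This settles the case where $t_k$ stays away from $0$. Otherwise, after a fixed dilation, the rescaled flows are defined on $[-2,\tau_k]$ with $\tau_k\to\infty$. By Lemma \ref{lem:planes}, every sequence of slices $M^k_\tau$ subconverges to a sum of two planes, which we call a \emph{limit pair}. The slices change by $o(1)$ in unit time.

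Suppose that the conclusion fails, and let $\eta>0$ be small. Passing to a subsequence and decreasing $\tau_k$, we may assume that all limit pairs are within distance $\eta$ of $(P,Q)$, and that $M^k_{\tau_k}$ converges to a pair $(P',Q')$ at distance exactly $\eta$. Constants $C$ will not depend on $\eta$ or $k$. Errors $o(1)$ tend to zero as $k\to\infty$, uniformly in $\tau\in[0,\tau_k]$.

Fix smooth functions $\chi_0,\chi_1:\Sph^2\to[0,1]$, independent of $\eta$, as follows. The first equals $1$ near $g_P$ and $0$ near $g_Q$. The second equals $1$ on $\spt d\chi_0$ and vanishes near $g_P$ and $g_Q$. For $\eta$ small, these properties hold for every limit pair as well. Let $\zeta_0$ be a cutoff equal to $1$ on $\bB_1$ and supported in $\bB_2$. Let $R_k\to\infty$ slowly, and put
\[
 \zeta:=\zeta_0(e^{-\tau/2}z/R_k),\qquad \chi:=\zeta^2\chi_0(g),\qquad f:=\zeta\chi_1(g),
\]
\[
 \cE:=\int_{M^k_\tau}\zeta^2|\nabla g|^2\rho,\qquad \cS:=\int_{M^k_\tau}|S|^2\rho+\exp(-R_k^2e^\tau/8),\qquad \cD:=\cE+\cS .
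\]
Then $\int_0^{\tau_k}\cS\to0$. The exponential term bounds the Gaussian integral of any fixed polynomial over the set where $\zeta\ne1$, up to a constant. By \eqref{eq:g} and $z^\perp=2(S-H)$,
\begin{equation}\label{eq:basic}
 \int\big(|\nabla\chi|^2+|\nabla f|^2+\zeta^2|H|^2+\zeta^2|z^\perp|^2\big)\rho\leq C\cD .
\end{equation}

By Lemma \ref{lem:hull}, if $R_k$ grows slowly enough, we may use \eqref{eq:energy} with $J_0$ replaced by the midpoint of $[g_P,g_Q]$. For this choice $\Psi(g_{P'})+\Psi(g_{Q'})\geq4/|g_{P'}+g_{Q'}|$, and equality holds for the pair $(P,Q)$. Hence
\begin{equation}\label{eq:I}
 I:=\limsup_k\int_0^{\tau_k}\cD\,d\tau\ \leq\ \frac{8}{|g_P+g_Q|}-\frac{8}{|g_{P'}+g_{Q'}|}\ \leq\ C\eta .
\end{equation}

We shall use a Hardy inequality. Write $\jz:=(1+|z|^2)^{1/2}$. Suppose that $u$ is compactly supported and Lipschitz, that $0\leq u\leq1$, and that
\begin{equation}\label{eq:hardyhyp}
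 |\langle z,\nabla u\rangle|\leq2u+\jz W,\qquad \int W^2\rho\leq C\cD .
\end{equation}
Taking $Y=u^2z$ in \eqref{eq:firstvar} gives $\frac12\int|z|^2u^2\rho\leq6\int u^2\rho+\int\jz u\,(2W+|S|)\rho$. So, for an absolute constant $R_0\geq1$,
\begin{equation}\label{eq:hardy}
 \int\jz^2u^2\rho\leq C\int_{\bB_{R_0}}u^2+C\cD .
\end{equation}

\begin{Claim}[The transition region]\label{cl:mid}
For large $k$ we have $\int\jz^2f^2\rho\leq C\cD$ and $\int_{\bB_{R_0}}f^2=o(1)\cD$. If $P,Q$ are transverse, then $f=0$ outside $\bB_1$. If they meet along a line, then $\dist(z,P\cap Q)\leq C\eta|z|$ on $\{f\ne0\}\setminus\bB_1$.
\end{Claim}
\begin{proof}
The area of $\{f\ne0\}\cap\bB_{2R_0}$ is $o(1)$, by varifold convergence to limit pairs. The Michael--Simon inequality with a cutoff, the Cauchy--Schwarz inequality and \eqref{eq:basic} give $\int_{\bB_{R_0}}f^2\leq o(1)(\cD+\int f^2\rho)$. Together with \eqref{eq:hardy} for $u=f$, this proves the two estimates.

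Next take points with $f\ne0$ outside $\bB_1$. In the unrescaled flows they are points $(\hat z_k,\hat t_k)$ with $\sqrt{-\hat t_k}\leq|\hat z_k|\leq2R_k$. If $|\hat z_k|\leq1$, dilate by $1/|\hat z_k|$. The flows subconverge to a static limit pair, smoothly away from the intersection of its planes. Since $\chi_1(g)\neq0$ at our points, $\hat z_k/|\hat z_k|$ subconverges to a point of this intersection. For small $\eta$ this is impossible when $P,Q$ are transverse. Otherwise it places the limit within $C\eta$ of $P\cap Q$. If $1\leq|\hat z_k|\leq R$ for a fixed $R$, the same argument applies without dilation. It therefore applies up to the radius $2R_k$, if $R_k$ grows slowly enough.
\end{proof}

We now fit a plane to the sheet near $P$. Let $p_1,p_2$ be orthonormal linear coordinates on $P$, and $n_1,n_2$ on $P^\perp$, regarded as functions on $\R^4$. Choose $p_1$ to vanish on $P\cap Q$. A plane near $P$ is the zero set of $h=(h_1,h_2)$, where $h_j:=n_j-\sum_iB_{ji}p_i$ for a small matrix $B$. Define
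\[
 \Phi_{ij}:=\eta\tanh(p_ih_j/\eta),\qquad N_{ij}(\tau,B):=\int_{M^k_\tau}\chi\,\Phi_{ij}\,\rho .
\]
When slices converge to a limit pair, $N(\tau,\cdot)$ converges in $C^1$. The limit vanishes at the matrix of the first plane of the pair. At that matrix,
\begin{equation}\label{eq:dNdB}
 \partial N_{ij}/\partial B_{j'i'}=-2\delta_{ii'}\delta_{jj'}+O(\eta).
\end{equation}
By the implicit function theorem, for large $k$ there is a smooth path $B_k(\tau)$ with $N(\tau,B_k(\tau))=0$, which converges to that matrix along each such sequence of slices. Thus $B_k(0)\to0$, and $B_k(\tau_k)$ tends to the matrix $B'$ of $P'$. From now on $h$ is defined by $B_k(\tau)$. Put $m:=\min(1,\jz|h|)$.

\begin{Claim}[Excess estimate]\label{cl:excess}
For large $k$ we have $\int\jz^2\chi^2m^2\rho\leq C_\eta\cD$.
\end{Claim}
\begin{proof}
The function $\tilde m:=\jz|h|$ satisfies $0\leq\langle z,D\tilde m\rangle\leq2\tilde m$ and $|D\tilde m|\leq C\jz$. So $u=\chi m$ satisfies \eqref{eq:hardyhyp} with $W=C(|\nabla\chi|+\zeta|z^\perp|)$, and
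\begin{equation}\label{eq:exc}
 \int\jz^2\chi^2m^2\rho\leq C(E+\cD),\qquad E:=\int_{\bB_{R_0}}\chi^2|h|^2 .
\end{equation}
Suppose that $E/\cD\to\infty$ along a sequence of slices converging to a limit pair $(P'',Q'')$. Note that $E\to0$.

By \eqref{eq:exc}, the functions $v_k:=\chi h/\sqrt E$ are bounded in $L^2$ on each ball. Let $\varphi\in C_c^\infty(\R^4)$. The first variation formula for $\varphi^2\chi^2h_jDh_j$, together with \eqref{eq:basic}, bounds $\nabla v_k$ in $L^2$ on each ball. The Michael--Simon inequality for $\varphi^2|v_k|^2$ then bounds $v_k$ in $L^4$ on each ball, since $H\to0$ in $L^2$. So $|v_k|^2$ does not concentrate near $P''\cap Q''$. Away from this set the surfaces converge smoothly, and $v_k=0$ on the sheet near $Q''$. By Rellich's theorem $v_k$ subconverges, strongly in $L^2$ on balls, to a nonzero function $v$ on $P''$.

The first variation formula for $\chi(h_jD\varphi-\varphi Dh_j)$ and for $\chi h_j\varphi z$ gives
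\[
 \int\chi h_j\tr_{TM}D^2\varphi=O(\sqrt\cD),\qquad \int\chi h_j\big(3\varphi+\langle z,D\varphi\rangle\big)=O(\sqrt\cD).
\]
Thus $v$ is harmonic and homogeneous of degree one on all of $P''$, so it is linear. Finally $|\Phi_{ij}|\leq Cm$, so $\chi\Phi_{ij}/\sqrt E$ is bounded in $L^2(\rho)$ by \eqref{eq:exc}. We may therefore pass to the limit in $N/\sqrt E=0$, and obtain $\int_{P''}p_iv_j\rho=0$ for all $i,j$. Hence $v=0$, a contradiction.
\end{proof}

\begin{Claim}[The torque]\label{cl:torque}
The partial derivative of $N$ in $\tau$, evaluated at $B_k(\tau)$, satisfies
\[
 |\partial_\tau N_{ij}|\leq C\sqrt{\cD}\,\Big(\int f^2\big(p_i^2+|h|^2\big)\rho\Big)^{1/2}+C\eta\cD+C_\eta\sqrt{\cS\cD}.
\]
\end{Claim}
\begin{proof}
Write $\Phi=\Phi_{ij}$, so that $|\Phi|\leq\eta$ and $|D\Phi|\leq C(|p_i|+|h|)$. By \eqref{eq:g},
\[
 \partial_\tau\chi_0(g)=\rho^{-1}\Div\big(\rho\nabla\chi_0(g)\big)+O(|\nabla g|^2).
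\]
Use \eqref{eq:firstvar} and integrate by parts. Terms containing derivatives of $\zeta$ are $O(\sqrt{\cS\cD})$, so
\[
 \partial_\tau N_{ij}=\int\chi\langle D\Phi,S\rangle\rho-\int\zeta^2\langle\nabla\chi_0(g),\nabla\Phi\rangle\rho+O\big(\eta\cD+\sqrt{\cS\cD}\big).
\]
Since $\zeta^2|\nabla\chi_0(g)|\leq Cf\zeta|\nabla g|$, the second integral has the required bound.

For the first, compare $D\Phi$ with the infinitesimal rotation $K:=p_iDh_j-h_jDp_i$. We have
\[
 |D\Phi-K|\leq C|z|\tanh^2(p_ih_j/\eta)+2|h|\leq C_\eta\jz m .
\]
By Claim \ref{cl:excess}, replacing $D\Phi$ by $K$ costs at most $C_\eta\sqrt{\cS\cD}$. Since $\Div K=0=\langle z,K\rangle$, formula \eqref{eq:firstvar} gives
\[
 \int\chi\langle K,S\rangle\rho=-\int\langle\nabla\chi,K\rangle\rho .
\]
As $|K|\leq C(|p_i|+|h|)$, this is bounded in the same way as the second integral.
\end{proof}

Differentiate $N(\tau,B_k(\tau))=0$, use \eqref{eq:dNdB}, and integrate over $[0,\tau_k]$. The last term in Claim \ref{cl:torque} contributes $o(1)$, since $\int\cS\to0$ and $\int\cD$ is bounded. All of this applies equally with $P$ and $Q$ exchanged.

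\emph{Suppose that $P,Q$ are transverse.} Claims \ref{cl:mid} and \ref{cl:torque} give $|B'|\leq C\eta I$. By \eqref{eq:I} we get $\eta\leq C\eta^2$, which is false for small $\eta$. This proves the proposition for all transverse pairs.

\emph{Suppose that $P,Q$ meet along a line.} Then $P',Q'$ are not transverse. Otherwise some earlier slices would converge to a transverse pair close to, but different from, $(P',Q')$, contrary to the case just proved. On $\{f\ne0\}\setminus\bB_1$ we have $|p_1|+|h|\leq C\eta|z|$. So the same two claims give
\begin{equation}\label{eq:B}
 |B'|\leq CI,\qquad |B'_{j1}|\leq C\eta I\leq C\eta^2 .
\end{equation}
In particular $\eta\leq CI$.

Write the unit $2$-vectors of the planes as $\xi_P=e_P\wedge e_0$ and $\xi_Q=e_Q\wedge e_0$, where $e_0$ spans $P\cap Q$ and $e_P,e_Q\perp e_0$. By \eqref{eq:B}, $\xi_{P'}=\xi_P+e_P\wedge\nu+O(\eta^2)$ with $\nu\perp P$ and $|\nu|\leq C\eta$. The term $e_P\wedge\nu$ is orthogonal to $\xi_Q$, because both factors are orthogonal to $e_0$. The same holds with $P,Q$ exchanged, so
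\[
 \langle\xi_{P'},\xi_{Q'}\rangle=\langle\xi_P,\xi_Q\rangle+O(\eta^2).
\]
For any two planes, $\langle g_P,g_Q\rangle=\langle\xi_P,\xi_Q\rangle+*(\xi_P\wedge\xi_Q)$. The last term vanishes for both $(P,Q)$ and $(P',Q')$, as neither pair is transverse. Therefore $|g_{P'}+g_{Q'}|=|g_P+g_Q|+O(\eta^2)$, and \eqref{eq:I} gives $I\leq C\eta^2$. Again $\eta\leq C\eta^2$. This contradiction proves Proposition \ref{prop:drift}. \qed

\subsection{Two consequences}

\begin{corollary}\label{cor:down}
Let $\Sigma^k_t$, $-1\leq t<0$, be admissible with $\Sigma^k_{-1}\to P\cup Q$. Suppose that its parabolic dilations by factors $1/r_k\to\infty$ converge to a Brakke flow with entropy greater than $1$. Then the entropy is $2$, and every blow-down of this flow is $P\cup Q$.
\end{corollary}
\begin{proof}
The entropy is an integer, and it is at most $2$ by monotonicity. Along a subsequence, any blow-down is the limit of slices $\Sigma^k_{t_k}/\sqrt{-t_k}$ whose Gaussian areas tend to $2$. Apply Proposition \ref{prop:drift}.
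\end{proof}

For exact Lagrangian flows, a statement like the next one is obtained from a primitive of the Liouville form \cite{Neves07,LSS}. No such primitive is available here.

\begin{lemma}[Separation of the sheets]\label{lem:sep}
Let an admissible sequence converge to the static pair $P\cup Q$ for $-4<t<0$. Then there are times $t_k\in[-2,-1]$ such that $\dist(g,\{g_P,g_Q\})\to0$ uniformly on bounded subsets of $\Sigma^k_{t_k}$.
\end{lemma}
\begin{proof}
Fix $R$ and a neighborhood $O$ of $\{g_P,g_Q\}$. Call a point of the flow in $\bB_R\times[-2,-1]$ \emph{bad} if $g\notin O$ there. We claim that for some $\gamma>0$ and all large $k$, each bad point $(z,t)$ has a radius $r\leq1$ with
\begin{equation}\label{eq:quant}
 \int_{t-r^2}^t\int_{\bB_r(z)}|\nabla g|^2\geq\gamma r^2 .
\end{equation}
If not, there are bad points $X_k$ for which the left side is $o(r^2)$, uniformly in $r\leq1$. They subconverge to a point over $P\cap Q$. So the flows centered at $X_k$ still converge to $P\cup Q$. If $X_k$ were a multiple point of the immersion, Proposition \ref{prop:drift} would show that the tangent planes there converge to $P$ and $Q$, and $X_k$ would not be bad. So the density at $X_k$ is $1$, and $\Theta(X_k,r_k)=3/2$ for some $r_k\to0$.

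Dilate about $X_k$ by $1/r_k$. By Corollary \ref{cor:down}, the limit has blow-down $P\cup Q$. Let $u\geq0$ be a smooth function of $g$ which vanishes near $g_P,g_Q$ and equals $1$ outside $O$. Then $|(\partial_t-\Delta)u|\leq C|\nabla g|^2$, and the integral of the right side over compact sets tends to zero. The limit has density one at the origin, so the convergence is smooth near it. Thus \eqref{eq:mono}, with a cutoff, gives $1\leq\liminf_k\int u\rho_0$ at every fixed negative time. This lower limit tends to $0$ as the time tends to $-\infty$, because the blow-down is $P\cup Q$. This proves \eqref{eq:quant}.

By \eqref{eq:mono} and \eqref{eq:energy}, $\int_{-3}^{-1}\int_{\bB_{R+1}}|\nabla g|^2\to0$, since $\int\zeta^2\Psi\rho_0$ has the same limit at both ends. Apply Vitali's covering lemma to the intervals $[t-r^2,t]$ in \eqref{eq:quant}. The set of times at which there is a bad point has measure tending to zero. Now let $R$ grow and $O$ shrink slowly with $k$.
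\end{proof}

At the times $t_k$, the part of the surface in a fixed ball splits into two open and closed pieces $\Sigma^k_P$ and $\Sigma^k_Q$, according to the value of $g$. Each lies within $o(1)$ of its plane. Each is a single graph away from $P\cap Q$, and so projects to its plane with degree one.

\section{Classification of ancient flows}\label{sec:ancient}

We prove Theorem \ref{thm:ancient}. Let $\Sigma_t$, $t\leq0$, be as in the statement, and assume that it is not a static union of planes. By Lemma \ref{lem:planes} its entropy is $2$, and it has a blow-down which is a sum of two planes $P,Q$. By Lemma \ref{lem:hull}, $g$ takes values in $[g_P,g_Q]$. If $g_P=g_Q$, the flow is a static complex curve with density $2$ at infinity. It is then algebraic of degree two.

Assume from now on that $g_P\ne g_Q$. By Proposition \ref{prop:drift}, $P\cup Q$ is the only blow-down. After a rotation, the arc lies on the equator of Section \ref{ss:JLT}. So the flow is Lagrangian, and its angle $\theta$ is a bounded solution of the heat equation.

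Each $\Sigma_t$ is embedded. Indeed, at a multiple point the density equals the entropy, so the flow is a static pair of intersecting planes up to that time. By \eqref{eq:mono} it stays in their affine span, in which the planes cross transversally. So multiple points persist, and the flow is static for all time.

If $P,Q$ were transverse, the pieces $\Sigma^k_P,\Sigma^k_Q$ of a blow-down sequence would have intersection number $\pm1$, contrary to embeddedness. So they meet along a line, and we may assume that they are given by \eqref{eq:PQ}. It remains to prove the following.

\begin{proposition}\label{prop:translator}
Up to the map $z_2\mapsto-z_2$, the flow is a translate of $rL_\sigma+te/r$ for some $r>0$.
\end{proposition}

\subsection{The flow moves by translation}
We follow the strategy of \cite{LSS}, with a dimension count in the manner of \cite{CM20}. We use \cite[Proposition 3.7]{LSS}, which states the following, after rescaling. Let Lagrangian flows on $[-4,0]$ with uniform area ratios and uniformly bounded angles converge to a static pair of planes with distinct angles. Let $u_k$ be solutions of the heat equation along them, with polynomial growth and with $\int u_k^2\rho_0\leq C$ at time $-4$. Then $u_k$ subconverges, smoothly away from the initial time and the intersection, to a pair of smooth solutions of the heat equation, one on each plane.

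Let $\cW$ be the space of affine functions on $\R^4$, and let $\cV:=\cW\oplus\R\theta$, of dimension $6$. For $u\in\cV$, the quantity $\|u\|_t^2:=\int_{\Sigma_t}u^2\rho_0$ is nonincreasing in $t<0$.

\begin{Claim}\label{cl:relation}
Some nonzero element of $\cV$ vanishes on the flow.
\end{Claim}
\begin{proof}
Otherwise $\|\cdot\|_t$ is a norm for all $t\leq t_0$, for some $t_0$. Its Gram determinant in a fixed basis satisfies $G(t)\leq C|t|^4$. So there are $s_k\to-\infty$ with $\limsup G(4s_k)/G(s_k)\leq4^4$. Dilate so that $s_k=-1$. Choose a basis of $\cV$ which is orthonormal at time $-1$ and orthogonal at time $-4$. The squared norms at time $-4$ are at least $1$, and their product is at most $4^4+o(1)$. So the basis subconverges to six solutions on the disjoint union $P\sqcup Q$.

By \eqref{eq:mono} and the Cauchy--Schwarz inequality, the basis functions satisfy $u^2\leq Ce^{C|z|^2}$ for $-3\leq t\leq-1$, and $u^2\leq Ce^{|z|^2/8}$ at $t=-1$. Hence the limits are orthonormal at time $-1$. Expand them in Hermite polynomials. The squared norm of a component of degree $j$ is proportional to $|t|^j$. On $P\sqcup Q$, degree $0$ has dimension $2$ and degree $1$ has dimension $4$. So the Gram determinant of the limits is $\sum_{j\geq4}c_j|t|^j$, with $c_j\geq0$ and $\sum c_j=1$. By the inequalities of Fatou and Hadamard it is at most $4^4$ for all $t>-4$. Thus $c_4=1$. This means that $\cV$ converges to the space of all pairs $(u_P,u_Q)$ of affine functions.

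The limit of $\cW$ is a subspace of dimension $5$. It contains the four-dimensional space of pairs which agree along $P\cap Q$. It does not contain $\theta$, since the distance from $\theta$ to $\cW$ is nonincreasing in $t$ and positive at $t_0$. So there are affine functions $\ell_k$ converging to a pair $(\ell_P,\ell_Q)$ whose difference is nonconstant along $P\cap Q$. The map $F_k:=(z_1,x_2,\ell_k)$ is an affine isomorphism for large $k$. Otherwise the $\ell_k$ would be affine functions of $(z_1,x_2)$ with bounded coefficients, and $\ell_P=\ell_Q$ along $P\cap Q$.

Take the times $t_k$ of Lemma \ref{lem:sep}. We claim that $\ell_k$ converges uniformly to $\ell_P$ on $\Sigma^k_P$, and to $\ell_Q$ on $\Sigma^k_Q$. This needs proof only along points tending to some $z_0\in P\cap Q$. Choose constants with $\beta_0+\beta_1\theta$ equal to $\ell_P(z_0)$ on $P$ and to $\ell_Q(z_0)$ on $Q$. Apply \eqref{eq:mono} to $|\ell_k-\beta_0-\beta_1\theta|$ at a small scale $r$. Its values at those points are at most $Cr+o(1)$. Since $\theta$ converges uniformly on each piece, the claim follows.

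Thus $F_k(\Sigma^k_P)$ and $F_k(\Sigma^k_Q)$ approach the graphs of $\ell_P$ and $\ell_Q$ uniformly and with degree one. These graphs are transverse planes. If the ball was chosen large enough, the two pieces have intersection number $\pm1$. This contradicts embeddedness.
\end{proof}

The linear part of the relation is bounded on the flow, so it vanishes on $P\cup Q$ and is a multiple of $y_2$. The function $\theta$ is not constant. Neither is $y_2$: otherwise $e$ would be tangent to the Lagrangian surfaces, and $\Sigma^k_P,\Sigma^k_Q$ would be products of $\R e$ with two plane curves which cross. After a translation, a dilation and possibly $z_2\mapsto-z_2$, we therefore have $y_2=-\theta$. So $\Sigma_t=L+te$.

The surface $L$ is connected, since otherwise each component has entropy one and is a plane. For $\Delta_e:=\Delta+\langle e,\nabla\cdot\rangle$ we have $\Delta_ez=e$ on $L$. The strong maximum principle gives $0<y_2<\sigma$.

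\subsection{Asymptotics ahead of the tip}

\begin{lemma}\label{lem:asymp}
After a translation in $z_1$, and for $a$ large, $L\cap\{x_2\geq a\}$ consists of two graphs, which lie within $Ce^{-x_2/2}$ of $P$ and of $Q+(0,i\sigma)$ respectively.
\end{lemma}
\begin{proof}
Let $Z$ be a regular level set of $y_2$, for a value in $(0,\sigma)$. On any Lagrangian surface $*dy_2=\im(e^{-i\theta}dz_1)$. Along $Z$ this form is exact, because $\theta$ is constant. It also vanishes nowhere on $Z$. So $Z$ has no compact component.

A point $z\in L$ corresponds to the point $(z-x_2e,-x_2)$ of the flow. Blow-downs converge smoothly away from $\R e$ up to time $0$. Hence $|z_1|=o(\sqrt{x_2})$ as $z\to\infty$ in $Z\cap\{x_2\geq0\}$. By Lemma \ref{lem:sep}, $Z$ misses a sequence of hyperplanes $\{x_2=a_k\}$ with $a_k\to\infty$. The part of $Z$ between two of them is compact, hence empty.

So $L\cap\{x_2>a_1\}$ splits into two parts, according to the value of $y_2$. On $\{t<0\}$, the blow-downs of each part converge to a plane of multiplicity one, and hence converge smoothly. Therefore the tangent planes of the two parts tend to $P$ and $Q$ as $z\to\infty$ in $\{x_2>a_1\}$.

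For large $a$, the function $u:=\dist(T_zL,\{P,Q\})^2$ satisfies $\Delta_eu\geq0$ on $\{x_2\geq a\}$. This is because the Gauss map is $\Delta_e$-harmonic and the squared distance is convex near $P$ and $Q$. Also $\Delta_ee^{-x_2}=(|\nabla x_2|^2-1)e^{-x_2}\leq0$. The maximum principle gives $u\leq Ce^{-x_2}$. Each part is thus a graph over a half-plane with gradient $O(e^{-x_2/2})$, and it converges to an affine plane at this rate. The heights $y_2$ of these planes are $0$ and $\sigma$. A translation in $z_1$ puts them in the stated position.
\end{proof}

\subsection{The trace inequality}
We use \cite[Lemma 3.1]{LW}, applied to the plane $iE$ and the matrix $-A$. Let $A$ be a real symmetric matrix, let $\beta\in(0,\pi]$, and suppose that $\sum_j\arccot\lambda_j(A)\leq\beta$. Then on every Lagrangian plane $E$ with angle $\beta$ modulo $\pi$,
\begin{equation}\label{eq:trace}
 \sum_j\langle\nabla x_j,\nabla y_j\rangle\leq\sum_{j,l}A_{jl}\langle\nabla y_j,\nabla y_l\rangle .
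\end{equation}
The lemma is stated there in dimension at least three. The two-dimensional case follows by applying it to $E\times\R$ and $(A+\eps)\oplus\lambda$, with $\lambda$ large, and letting $\eps\to0$.

The potential $U$ in \eqref{eq:U} is singular at $y_2=0$, so we approximate it. For small $\delta>0$, the image of $L_{\sigma+\delta}$ under $z\mapsto(e^{i\delta}z_1,z_2-i\delta)$ is the gradient graph of a function
\[
 U_\delta(y)=\tfrac12y_1^2\cot\psi_\delta(y_2)+\kappa_\delta(y_2),\qquad-\delta<y_2<\sigma .
\]
This function again satisfies \eqref{eq:phase}. Here $\psi_\delta$ is Lipschitz and increases from $\delta$ to $\phi$, and $\kappa_\delta$ is continuous up to the endpoints.

Let $z^*:=(e^{i\phi}\bar z_1,\bar z_2+i\sigma)$. This reflection fixes $e$ and exchanges the two planes in Lemma \ref{lem:asymp}. The reflected surface is Lagrangian with angle $\pi-y_2^*$ modulo $\pi$. So \eqref{eq:trace} applies both to $L$ and to its reflection:
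\[
 \Delta_eU_\delta(y)\geq\sum_j\langle\nabla x_j,\nabla y_j\rangle,\qquad
 \Delta_eU_\delta(y^*)\geq\sum_j\langle\nabla x_j^*,\nabla y_j^*\rangle .
\]
The terms with $j=2$ cancel in the sum. Hence
\[
 V_\delta:=U_\delta(y)+U_\delta(y^*)-\tfrac12(x_1y_1+x_1^*y_1^*)-\kappa_\delta(0)-\kappa_\delta(\sigma)
\]
satisfies $\Delta_eV_\delta\geq0$ on $L$. It has quadratic growth. By Lemma \ref{lem:asymp}, $V_\delta=o(1)+O(|z|^2e^{-x_2/2})$ as $x_2\to+\infty$. Apply \eqref{eq:mono} to $(V_\delta)_+$. On $L$, the Gaussian at time $-t$ is centered at $z_0+te$ and has width $\sqrt t$. So the integrals tend to zero as $t\to\infty$, and $V_\delta\leq0$.

Let $\delta\to0$, and define $s$ on $L$ by $y_2=b(s)$. We have $y_2^*=b(-s)$, $\psi(-s)=\phi-\psi(s)$ and $\kappa(s)+\kappa(-s)=\kappa(+\infty)$. So the terms involving $\kappa$ cancel in the limit, and the remaining ones give
\[
 0\geq\lim_{\delta\to0}V_\delta=\frac{\sin\phi}{2\sin\psi\,\sin(\phi-\psi)}\,\big(\im(e^{-i\psi}z_1)\big)^2,\qquad\psi=\psi(s).
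\]
Thus $z_1=u\,w(s)$ for a real function $u$ on $L$. Put $v:=x_2-\frac12(s^2-u^2)$. The Lagrangian condition becomes $dv\wedge ds=0$. On the nonempty open set where $ds\ne0$, we therefore have $v=v(s)$ locally. There $\Omega$ is given by \eqref{eq:Omega} plus $w\,v'(s)\,du\wedge ds$. As $\theta=-b(s)$ and $b'>0$, this forces $v'=0$. By analyticity $v$ is constant. So $L$ is a translate of $L_\sigma$. This proves Proposition \ref{prop:translator} and Theorem \ref{thm:ancient}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Fix $\sigma$, write $L:=L_\sigma$, and let $P,Q$ be as in \eqref{eq:PQ}. For planes with $g$ near the arc $[g_P,g_Q]$, we let $\theta$ denote the longitude of $g$.

\subsection{The initial surfaces}
Choose smooth functions $\gamma_1\geq1$ and $0\leq\gamma_2\leq2$ on $\R$, such that $\gamma_1(x)=1$ for $x\leq3$, $\gamma_1(x)=x$ for $x\geq4$, $\spt\gamma_2\subset(1,3)$ and $\gamma_2(2)=2$. Choose a smooth $\beta:\C\to[0,1]$ which equals $0$ for $|z_1|\leq1$ and $1$ for $|z_1|\geq2$. Put
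\[
 \Gamma_k(z_1,x_2):=\gamma_1(x_2/k)-\beta(k^{-1/4}z_1)\,\gamma_2(x_2/k).
\]
Let $L^k$ be obtained from $L$ by replacing the coordinate $y_2$ with $\Gamma_ky_2$. The map $(z_1,x_2)$ is injective on $L\cap\{z_1\ne0\}$, and $\Gamma_k\geq1$ near $\{z_1=0\}$. So $L^k$ is embedded. Its tangent planes differ from those of $L$ by $o(1)$.

The shape of $L^k$ can be read off from \eqref{eq:JLT}. As $z\to\infty$ on $L$ we have $u^2+s^2\sim2|z|$. If $|s|\to\infty$, the surface near $z$ is asymptotically flat at the scale $|z|^{1/2}$, and parallel to $P$ or $Q$. If $s$ stays bounded, then $x_2\to-\infty$, and at this scale the surface converges to the product of $\R e$ with the two disjoint curves $\pm\sqrt2\,w(\R)$. Two sheets come within distance $o(|z|^{1/2})$ of each other only near the positive $x_2$-axis. There, for $x_2\geq4k$, the sheets of $L^k$ are about $\sigma x_2/k$ apart. Thus outside $\bB_{k^2}$ the surface $L^k$ is a single graph with small gradient at every scale $o(k)$.

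For large $R$, the surface $L^k$ meets $\partial\bB_R$ almost orthogonally and $L^k\cap\bB_R$ is a disc. So
\[
 \{(z,\xi)\in L^k\times\R:|z|^2+\xi^2=R^2\}
\]
is an embedded $2$-sphere in the $4$-sphere of radius $R$. Project it stereographically to $\R^4$ from the point $(-R\,\partial_{y_2},0)$. The conformal factor is uniformly bounded on the surface. Near each of the two poles $(0,\pm R)$, the image converges smoothly to a congruent copy of $L^k$ as $R\to\infty$.

Take $R=R(k)$ large, and let $\cU_k$ be a sufficiently small open neighborhood of the resulting embedding. Then every sequence $\Sigma^k_0\in\cU_k$ has uniformly bounded area ratios and curvature, and the following properties.
\begin{enumerate}[label=(\alph*)]
\item There are two distant \emph{centers}. Within distance $4k^2$ of either one, after an isometry, $\Sigma^k_0$ is a normal graph over $L^k$ with $C^k$ norm $o(1)$.
\item At distance at least $k^2$ from both centers, the curvature is $o(1)$, and $\Sigma^k_0$ is a single graph with gradient $o(1)$ in each ball of radius $k^{3/4}$ which is centered on it.
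\end{enumerate}
We show that for every such sequence the conclusions of Theorem \ref{thm:main} hold for large $k$. It follows that $\cU=\cU_k$ works for large $k$.

Let $T_k$ be the first singular time. The pointed limits of $\Sigma^k_0$ are copies of $L$ and planes. Complete flows with bounded curvature are unique \cite{CY}. So on bounded time intervals the curvature stays bounded, and the pointed limits of the flows are translating copies of $L$ and static planes. In particular $T_k\to\infty$.

From now on we consider only times $t<T_k$ with $t\leq5k$. By (b) and pseudolocality, the flow stays regular at distance at least $2k^2$ from the centers, and its tangent planes there change by $o(1)$. We work in the ball $\bB_{3k^2}$ about one center, in the coordinates of (a). On its parabolic boundary $g$ is within $o(1)$ of $[g_P,g_Q]$. Let $J_0$ be the midpoint of this arc. By \eqref{eq:g}, the minimum principle applies to $\langle g,J_0\rangle$ and the maximum principle to the quotients $\langle g,v\rangle/\langle g,J_0\rangle$. Hence
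\begin{equation}\label{eq:arc}
 \dist(g,[g_P,g_Q])=o(1)\qquad\text{in }\bB_{3k^2}.
\end{equation}
So all rescalings about points of $\bB_{2k^2}$, at scales $O(\sqrt k)$, are admissible. Their limits are Lagrangian wherever the convergence is smooth.

\subsection{A singularity forms}
We measure the position of the tip by
\[
 a_k(t):=\max\big\{x_2:\ z\in\Sigma^k_t\cap\overline{\bB}_{3k^2},\ \theta=-\sigma/2\big\}.
\]
This function is upper semicontinuous, and $a_k(1)\to1$. When $a_k(t)\geq0$, the maximum is attained in $\bB_{2k^2}$.

\begin{Claim}\label{cl:tip}
Let $t_k\geq1$ and $a_k(t_k)\geq0$, and let the maximum be attained at $X_k=(z_k,t_k)$. Then, along a subsequence, there are scales $0<r_k\leq\sqrt{t_k}$ such that the flows dilated about $X_k$ by $1/r_k$ converge smoothly, for times in $[-1,0]$, to a translate of $L+te$.
\end{Claim}
\begin{proof}
If $t_k$ is bounded, take $r_k=1$. The planar pointed limits based in $\{x_2\geq0\}$ have angle $0$ or $-\sigma$, so the limit is $L$. Assume then that $t_k\to\infty$. We first prove:
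\begin{quote}
$(*)$ Suppose that dilations about $X_k$ converge, at some negative time, to the union of at most one translate of $P$ and at most one translate of $Q$. Then they converge to the static pair $P\cup Q$ from that time up to time $0$.
\end{quote}
If there are fewer than two planes, or if they are disjoint, then the limit is static and the convergence is smooth, by pseudolocality. This contradicts $\theta(X_k)=-\sigma/2$. So the planes lie in one hyperplane $\{y_2=\text{const}\}$, and by \eqref{eq:mono} so does the limit flow.

If some point at time $0$ has density $2$, the limit is static. The origin then lies on both planes, again because $\theta(X_k)=-\sigma/2$, and $(*)$ holds. Otherwise the convergence at time $0$ is smooth, and the limit slice is an embedded Lagrangian surface in the hyperplane. It is therefore the product of $\R e$ with an embedded curve. By pseudolocality this curve has four ends, parallel to the rays of $\R\cup e^{i\phi}\R$. Being embedded, it has an arc joining two adjacent rays. Along this arc $\theta$ takes values on both sides of $-\sigma/2$. So the dilated surfaces contain points with $\theta=-\sigma/2$ and with $x_2$ close to $1$. This contradicts the choice of $X_k$, and proves $(*)$.

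Since $x_2(z_k)\geq0$, the surfaces $(\Sigma^k_0-z_k)/\sqrt{t_k}$ subconverge to a configuration as in $(*)$. Hence they converge to $P\cup Q$. As in the proof of Lemma \ref{lem:sep}, $X_k$ is not a multiple point, and $\Theta(X_k,r_k)=3/2$ for some $r_k=o(\sqrt{t_k})$.

By Corollary \ref{cor:down}, the limit flow at the scale $r_k$ has blow-down $P\cup Q$. If it had a point of density $2$, it would be a translate of $P\cup Q$ at earlier times, and $(*)$ would contradict $\Theta=3/2$. So the convergence is smooth everywhere. The limit is not a union of translates of $P$ and $Q$, because $\theta=-\sigma/2$ at the origin. By Proposition \ref{prop:translator} it is a translator with velocity parallel to $e$. Its level set $\{\theta=-\sigma/2\}$ is a parabola which opens in the direction opposite to the velocity. By the choice of $X_k$, the velocity is a positive multiple of $e$. Multiplying $r_k$ by a constant proves the Claim.
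\end{proof}

\begin{Claim}\label{cl:scale}
In Claim \ref{cl:tip}, write $a_k:=a_k(t_k)$ and $d_k:=1-\gamma_2(a_k/k)$. Suppose that $a_k\leq k/2$, or that $a_k\leq2k$ and $t_k\geq k/5$. Then $r_k=d_k+o(1)$.
\end{Claim}
\begin{proof}
Let $v:=y_2+d_k\theta$. The Hessian of the longitude vanishes along the equator. So \eqref{eq:g} and \eqref{eq:arc} give $|(\partial_t-\Delta)v|\leq o(1)|\nabla g|^2$. The total Gaussian energy of $g$ is bounded, by \eqref{eq:energy}. Apply \eqref{eq:mono} to $|v|$, with a cutoff in $\bB_{3k^2}$. For every point $X'$ of the flow at time $t_k$ and at distance $O(\sqrt{t_k})$ from $z_k$, we get
\[
 |v(X')|\leq\int_{\Sigma^k_0\cap\bB_{3k^2}}|v|\,\rho_{X'}+o(1).
\]
At time $0$ we have $v=(\Gamma_k-d_k)\,b(s)+o(1)$. The Gaussian has width $\sqrt{t_k}=o(k)$. So on its scale $\Gamma_k-d_k=o(1)$, except possibly on the set
\[
 \{|z_1|\leq2k^{1/4},\ k\leq x_2\leq3k\}.
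\]
If $a_k\leq k/2$, this set is at distance at least $k/2$ from $z_k$. If $t_k\geq k/5$, its Gaussian area is $O(k^{-1/4})$. In both cases $v(X')=o(1)$.

Compare two such points, corresponding to fixed points of $L$ with different angles. By Claim \ref{cl:tip}, the difference of their values of $y_2$ is $-r_k(1+o(1))$ times the difference of their angles. The Claim follows.
\end{proof}

\begin{proposition}\label{prop:finite}
For large $k$ we have $T_k\leq5k$.
\end{proposition}
\begin{proof}
Suppose that $T_k>5k$. On $L$ we have $\nabla\theta\neq0$. So in the setting of Claim \ref{cl:tip}, the implicit function theorem gives a smooth path through $X_k$ in $\{\theta=-\sigma/2\}$, parametrized by time, with
\[
 dx_2/dt=(1+o(1))/r_k\qquad\text{at }t_k .
\]
The function $x_2$ along this path touches $a_k$ from below at $t_k$. This holds along a subsequence of any sequence of times. So for large $k$, at every $t\geq1$ with $a_k(t)\geq0$, the function $a_k$ is touched from below by a smooth function with positive slope. As $a_k$ is upper semicontinuous, it is continuous and increasing on $[1,5k]$.

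While $a_k\leq k/2$, Claim \ref{cl:scale} shows that these slopes can be taken in $[1/2,2]$. So $a_k$ does not reach $k/2$ before the time $k/5$. Claim \ref{cl:scale} therefore applies for as long as $a_k\leq2k$. Since $d_k\leq1$, it gives slopes at least $1/2$. Thus $a_k(t_k)=2k$ for some $t_k\leq4k+1$. At this time $d_k=-1$, so $r_k=-1+o(1)$. This is absurd.
\end{proof}

\subsection{Identification of the singularity}
Let $X_k=(z_k,T_k)$ be any singular point. It lies within $2k^2$ of a center, and its density is an integer which is at least $2$. So $\Theta(X_k,\sqrt{T_k})\geq2$. We claim that
\begin{equation}\label{eq:start}
 (\Sigma^k_0-z_k)/\sqrt{T_k}\to P\cup Q .
\end{equation}
Recall that $T_k\to\infty$ and $T_k\leq5k$. If $x_2(z_k)\geq k/2$, any limit consists of at most one translate of each of $P$ and $Q$. Its Gaussian area is at least $2$, so it equals $P\cup Q$. If $x_2(z_k)<k/2$, the limit is the same as that of $(L-z_k)/\sqrt{T_k}$. We then apply Proposition \ref{prop:drift} to the flows $L-z_k+(t+T_k)e$, $t\leq-T_k$, starting from times so negative that the rescaled slices converge to $P\cup Q$. This proves \eqref{eq:start}.

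By \eqref{eq:start} and Proposition \ref{prop:drift}, for large $k$ each tangent flow at $X_k$ is a pair of multiplicity one planes $P_k\cup Q_k$, and $(P_k,Q_k)\to(P,Q)$. In particular $\sigma':=\dist(g_{P_k},g_{Q_k})$ is positive and within $\eps$ of $\sigma$.

Fix such a $k$. By Proposition \ref{prop:drift}, the tangent flow at $X_k$ is unique. The usual choice of points of almost maximal curvature gives a smooth non-flat ancient limit of dilations whose centers converge to $X_k$. Consider any such limit. At scales tending to zero sufficiently slowly, the dilations about the same centers converge to $P_k\cup Q_k$. By Corollary \ref{cor:down}, the limit is a symplectic flow with entropy $2$ and blow-down $P_k\cup Q_k$. It is not flat, and it is not a complex curve since $\sigma'>0$. By Theorem \ref{thm:ancient} it is a Joyce--Lee--Tsui translator. Hence $P_k$ and $Q_k$ meet along a line at the angle $\sigma'$, and the limit is similar to $L_{\sigma'}$.

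Finally, the curvature of a translator does not decay as $t\to-\infty$, so the singularity is not of Type I. This proves Theorem \ref{thm:main}. \qed

\end{document}
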